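\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\M{{\mathbb M}}
\def\id{\operatorname{id}}
\def\tr{\operatorname{tr}}

\begin{document}
\title{A monotone entropy for noncommutative Bernoulli shifts over nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define a conjugacy invariant for actions of countable groups on von Neumann algebras, and compute it for Bernoulli shifts over every group with the Haagerup property, free groups included. It follows that Connes--St\o rmer Bernoulli shifts of different entropies over such a group are not conjugate. Unlike the $f$-invariant and sofic entropy, the invariant cannot increase on passing to a subsystem. For example, the shift on $3\times 3$ matrices does not embed in the shift on $2\times 2$ matrices. So the Ornstein--Weiss example has no analogue for matrix algebras.
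\end{abstract}

\section{Introduction}

How much of Kolmogorov's entropy theory survives when the acting group is not amenable? For actions on probability spaces, entropy can survive as a conjugacy invariant [Bo10a], but it cannot remain monotone [OW87]. This paper takes up the question for actions on von Neumann algebras, where the answer turns out to be different. We first fix some terms.

A {\bf system} $(G,M,\varphi)$ consists of a countably infinite group $G$, a von Neumann algebra $M$ with a faithful normal state $\varphi$, and an action $\alpha$ of $G$ by $\varphi$-preserving automorphisms. Two systems over $G$ are {\bf conjugate}, or {\bf isomorphic}, if there is a $G$-equivariant state-preserving isomorphism between them. The first {\bf embeds} in the second if it is conjugate to an invariant subalgebra which is the range of a state-preserving conditional expectation. The expectation exists automatically when the states are traces. For commutative algebras, an embedding is the same thing as a factor map in the opposite direction.

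Let $A$ be a finite-dimensional $C^*$-algebra with a faithful state $\varphi$. The {\bf Bernoulli shift with base $(A,\varphi)$} is the infinite tensor product $(A,\varphi)^{\otimes G}$, on which $G$ acts by permuting the factors. Write $S(A)$ for the von Neumann entropy of $\varphi$, and $S(Z(A))$ for the entropy of its restriction to the center. When $A$ is the algebra $\M_n$ of $n\times n$ matrices with its normalized trace, we call this system the {\bf $n\times n$ shift}.

If $p=(p_1,\ldots,p_k)$ is a probability vector with positive entries, let $\varphi_p$ be the state on $\M_k$ with density matrix $\operatorname{diag}(p)$. The {\bf Connes--St\o rmer shift with weights $p$} is the restriction of the action to the centralizer $N_p$ of the state in $(\M_k,\varphi_p)^{\otimes G}$. For $k\ge2$ this is an action on the hyperfinite II$_1$ factor. It is the $k\times k$ shift when $p$ is uniform. Put $H(p)=-\sum_i p_i\log p_i$.

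Over $\Z$, Connes and St\o rmer introduced their entropy in order to tell these systems apart, and proved that $H(p)$ is a conjugacy invariant [CS75]. Their theory was extended to nontracial states in [CNT87, ST92]. Very recently, Nicoara and Popa proved the converse: Connes--St\o rmer shifts over $\Z$ with the same entropy are conjugate [NP26].

Over nonamenable groups, entropy theory has so far been a commutative subject. Bowen showed that base entropy is an invariant of commutative Bernoulli shifts over free groups [Bo10a], and then over sofic groups [Bo10b]. His arguments join two generating partitions, or read several local observables at once. Neither operation makes sense for noncommuting subalgebras. For groups with relative property (T), Popa proved that a Connes--St\o rmer shift remembers the group generated by the ratios $p_i/p_j$ [Po06], but that group is trivial for every $n\times n$ shift. For free groups, the crossed products of Bernoulli shifts with factor base do not remember the entropy [VV15]. As far as we know, it has been open whether the $2\times2$ and $3\times3$ shifts over a nonabelian free group are conjugate.

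A group has the {\bf Haagerup property} if the constant function $1$ is a pointwise limit of positive definite functions that vanish at infinity. Examples are amenable groups, free groups, surface groups, Coxeter groups and Thompson's groups [CCJJV01, Fa03].

\begin{thm}\label{thm:CS}
Let $G$ be a countably infinite group with the Haagerup property.
\begin{enumerate}
\item If the Connes--St\o rmer shift over $G$ with weights $q$ embeds in the one with weights $p$, then $H(q)\le H(p)$. In particular, conjugate Connes--St\o rmer shifts have equal entropies.
\item If $G$ has an element of infinite order, then the $m\times m$ shift embeds in the $n\times n$ shift if and only if $m\le n$.
\end{enumerate}
\end{thm}

The commutative analogue of this monotonicity is as false as it could be. Ornstein and Weiss found a factor map from the $2$-shift onto the $4$-shift over the free group of rank two [OW87]. In fact, over any nonamenable group all nontrivial commutative Bernoulli shifts factor onto each other [Bo19]. So the $2\times2$ shift over a nonabelian free group contains every commutative Bernoulli shift, and yet it does not contain the $3\times 3$ shift. For a general base, the part of the entropy which is monotone can be identified exactly.

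\begin{thm}\label{thm:general}
Let $G$ be as above, and let $(A,\varphi)$ and $(A',\varphi')$ be finite-dimensional bases.
\begin{enumerate}
\item If $(A',\varphi')^{\otimes G}$ embeds in $(A,\varphi)^{\otimes G}$, then $S(A')-S(Z(A'))\le S(A)-S(Z(A))$.
\item If the two Bernoulli shifts are conjugate, then $S(A')=S(A)$.
\end{enumerate}
\end{thm}

For free groups and commutative bases, part (2) is the invariance of base entropy proved in [Bo10a].

The invariant behind these results is defined for every system over every group. Let $B$ be a matrix algebra, and place a copy $B_g$ of it at each $g\in G$. A {\bf coupling} of $B$ with $(G,M,\varphi)$ is a $G$-invariant state on $B^{\otimes G}\otimes M$ which restricts to $\varphi$ on $M$. Let $<$ be the uniformly random order on $G$, and let $B_{<e}$ be the product of the copies that precede the identity. Define
$$h(G,M,\varphi):=\sup\ -\E\, S(B_e\,|\,B_{<e}\,M),$$
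where the supremum is over all $B$ and all couplings. Here $S(\cdot|\cdot)$ is conditional von Neumann entropy, which can be negative; see \S\ref{sec:invariant} for the precise definition. Our main theorem is the following.

\begin{thm}\label{thm:main}
The number $h(G,M,\varphi)$ is a conjugacy invariant, and $h(G,M',\varphi')\le h(G,M,\varphi)$ whenever $M'$ embeds in $M$. If $G$ has the Haagerup property, then the following hold.
\begin{enumerate}
\item If $M$ is generated by the translates of a finite-dimensional unital subalgebra $A$, and these translates commute with each other, then $h(G,M,\varphi)\le S(A)-S(Z(A))$.
\item For the Bernoulli shift with base $(A,\varphi)$, we have $h=S(A)-S(Z(A))$.
\item For the Connes--St\o rmer shift with weights $p$, we have $h=H(p)$.
\end{enumerate}
\end{thm}

Some hypothesis on $G$ is necessary. We show in \S\ref{sec:groups} that Theorem \ref{thm:CS} fails for every group that violates Kaplansky's direct finiteness conjecture over a finite field, and such a group is constructed in the recent preprint [Op26]. We prove nothing about infinite groups with property (T), and we do not prove an isomorphism theorem in the spirit of [NP26].

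Several ingredients come from elsewhere. Sauvageot and Thouvenot defined entropy by means of couplings with commutative systems [ST92]; we couple with noncommutative ones. Negative conditional entropy is the coherent information of Schumacher and Nielsen [SN96]. Random orders in entropy theory go back to Kieffer [Ki75], and have been applied to nonamenable groups in [Al17, AP18]. Over $\Z$, mutual information with a reference system has been used to compute the index of a quantum cellular automaton [RWW22]. The way in which we use a slowly varying field resembles spatial coupling in coding theory [KRU11].

The paper is arranged as follows. In \S\ref{sec:standard} we recall the entropy inequalities that we need. In \S\ref{sec:orders} we construct invariant random orders along which information arrives one site at a time, instead of arriving from infinity. This is the only place where the Haagerup property is used. In \S\ref{sec:AL} these orders are combined with mass transport to prove an Araki--Lieb inequality for mean entropy. Theorem \ref{thm:main} is deduced in \S\ref{sec:invariant}, and Theorems \ref{thm:CS} and \ref{thm:general} in \S\ref{sec:bernoulli}. The last section treats groups for which the results fail.

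\section{Some Standard Definitions}\label{sec:standard}

All algebras in this section are finite-dimensional $C^*$-algebras. We abbreviate ``unital completely positive'' to ucp.

\begin{defn}
Given a state on $X$, let $\rho$ be its density with respect to the trace that gives weight one to every minimal projection. The {\bf entropy} of $X$ is the trace of $-\rho\log\rho$, denoted $S(X)$. Given a state on $X\otimes Z$, the {\bf conditional entropy} is $S(X|Z)=S(XZ)-S(Z)$. Juxtaposition stands for the tensor product.
\end{defn}

\begin{lem}\label{lem:standard}
Consider a state on $X\otimes Z\otimes Z'\otimes Y$.
\begin{enumerate}
\item $|S(X|Z)|\le\log\dim X$.
\item If $\gamma:N\to Z$ is ucp and $X\otimes N$ carries the state pulled back by $\id\otimes\gamma$, then $S(X|Z)\le S(X|N)$. In particular, $S(X|ZZ')\le S(X|Z)$.
\item If $Y$ is commutative, then $S(X|ZY)+S(X|Z'Y)\ge0$.
\end{enumerate}
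\end{lem}

\begin{proof}
Part (1) follows from subadditivity and the Araki--Lieb inequality [AL70]. Part (2), and part (3) with trivial $Y$, are forms of strong subadditivity [LR73]; see also [OP93]. For general $Y$, apply (3) to the state conditioned on each minimal projection of $Y$, and average.
\end{proof}

Part (3) says that if $Z$ is strongly entangled with $X$, then a disjoint system $Z'$ can know very little about $X$. Classical information can be copied, and for that reason obeys no such constraint. This is the source of the difference between Theorem \ref{thm:CS} and the Ornstein--Weiss example.

\begin{defn}
For $\Lambda\subset G$, let $A_\Lambda$ be the algebraic tensor product of the copies $A_g$ of $A$ with $g\in\Lambda$. Left translation makes $G$ act on $A_G$. Given a state on a product of such algebras, the conditional entropy of a finite collection of tensor factors given an infinite collection is the infimum over its finite subcollections. The {\bf conditional mutual information} of two finite collections is
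$$I(X;X'|Z)=S(X|Z)-S(X|X'Z).$$
\end{defn}

By Lemma \ref{lem:standard}(2), the infimum is a decreasing limit. So the inequalities of Lemma \ref{lem:standard} remain true with infinite conditioning, and $I(X;X'|Z)=I(X';X|Z)\ge0$.

\begin{defn}
An {\bf invariant random order} is a random total order on $G$ whose law is invariant under left translation. The {\bf uniform order} $<$ is obtained by comparing independent uniform $[0,1]$-valued labels on the elements of $G$. We write $A_{<g}$ for $A_{\{k:\,k<g\}}$, and use the same convention for other orders and for sets.
\end{defn}

The reverse of the uniform order has the same law as the uniform order.

\section{Random Orders}\label{sec:orders}

\begin{defn}
A function $\Phi$ from the subsets of $G$ to $[0,c]$ is {\bf finitary} if $\Phi(\Lambda)$ is the supremum of $\Phi$ over the finite subsets of $\Lambda$, for every $\Lambda$. Given a total order $\prec$ on $G$, let
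$$D(\Phi,\prec)=\sum_{g\in G}\Big(\Phi(\{\preceq g\})-\Phi(\{\prec g\})\Big).$$
\end{defn}

A finitary function is Borel, monotone, and continuous along increasing unions. One should think of $\Phi(\Lambda)$ as the amount of information held by the sites in $\Lambda$. If the sites are revealed in the order $\prec$, then $D(\Phi,\prec)$ is the total amount that can be credited to individual sites. For a dense order this can be less than $\Phi(G)-\Phi(\emptyset)$, because information may appear at a moment when no site is being revealed. The next lemma controls the loss.

\begin{lem}\label{lem:order}
Suppose $G$ has the Haagerup property. Let $F\subset G$ be finite and let $\epsilon>0$. Then there is an invariant random order $\prec$ with the following properties.
\begin{enumerate}
\item It can be coupled with the uniform order so that the two agree on $F$ with probability at least $1-\epsilon$.
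\item For every finitary function $\Phi$ with values in $[0,c]$,
$$\E\, D(\Phi,\prec)\ge\Phi(F)-\Phi(G\setminus F)-c\epsilon.$$
\end{enumerate}
\end{lem}

\begin{proof}
By scaling we may take $c=1$. Put $K=3/\epsilon$. Let $\psi$ be a positive definite function on $G$ which vanishes at infinity and has $\psi(e)=1$. After replacing $\psi$ by $|\psi|^2$, we have $0\le\psi\le1$. Let $(\xi(g))_{g\in G}$ be the centered Gaussian process with covariance $\E\,\xi(g)\xi(k)=\psi(g^{-1}k)$. Let $(U(g))_{g \in G}$ be independent uniform $[0,1]$-valued variables, independent of $\xi$. Define
$$v(g)=K\xi(g)+U(g),\qquad\qquad g\prec k\iff v(g)<v(k).$$
Almost surely $v$ is injective, so $\prec$ is an invariant random order.

Let $a=K\xi(e)$ and $w=v-a$. The Haagerup property lets us take $\psi$ as close to $1$ on $F$ as we please, with $K$ held fixed. Then $w-U$ is small on $F$ with high probability. We choose $\psi$ so that, with probability at least $1-\epsilon/2$,
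\begin{equation}\label{eqn:good}
\text{$w$ and $U$ induce the same order on $F$, and $-1<w<2$ on $F$.}
\end{equation}
This proves (1).

The process $r=v-a\psi$ is independent of $a$, since $\xi(g)-\psi(g)\xi(e)$ is uncorrelated with $\xi(e)$. Fix $r$, and regard
$$w=w_a=r-a(1-\psi)$$
as a function of the real parameter $a$. Define
$$f(a)=\int_{-1}^2\Phi(\{w_a<t\})\,dt.$$
Since $1-\psi\ge0$, the function $f$ is nondecreasing, with values in $[0,3]$. So it is differentiable almost everywhere and $\int_\R f'\le3$. The density of $a$ is bounded by $1/(K\sqrt{2\pi})$. Hence
\begin{equation}\label{eqn:small}
\E\big[f'(a)\,\big|\,r\big]\le\frac{3}{K\sqrt{2\pi}}<\frac\epsilon2.
\end{equation}

We claim that if $f$ is differentiable at $a$ and $w=w_a$ is injective, then
\begin{equation}\label{eqn:derivative}
f'(a)\ge\Phi(\{w<2\})-\Phi(\{w<-1\})-D(\Phi,\prec).
\end{equation}
Fix $0<\eta<1$. The set $L=\{g:\psi(g)>\eta\}$ is finite. Let $\delta>0$ and put $\kappa=(1-\eta)\delta$. The function $w_{a-\delta}=w+\delta(1-\psi)$ is at least $w+\kappa$ outside $L$, and at least $w$ on $L$. So for every $t$,
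$$\{w_{a-\delta}<t+\kappa\}\subset\{w<t\}\cup\{g\in L:\ w(g)-\kappa<t\le w(g)\}.$$
When $\delta$ is small, the intervals $(w(g)-\kappa,w(g)]$ with $g\in L$ are disjoint, and the last set has at most one element. Integrating over $-1-\kappa<t<2-\kappa$ gives
$$f(a-\delta)\le\int_{-1-\kappa}^{2-\kappa}\Phi(\{w<t\})\,dt+\sum_{g\in L}\int_{w(g)-\kappa}^{w(g)}\Big(\Phi(\{w<t\}\cup\{g\})-\Phi(\{w<t\})\Big)\,dt.$$
Subtract this from $f(a)$, divide by $\kappa$, and let $\delta\to0$. Because $\Phi$ is continuous along increasing unions, all of the integrands are left continuous in $t$. We obtain
$$\frac{f'(a)}{1-\eta}\ge\Phi(\{w<2\})-\Phi(\{w<-1\})-\sum_{g\in L}\Big(\Phi(\{\preceq g\})-\Phi(\{\prec g\})\Big).$$
The sum is at most $D(\Phi,\prec)$. Letting $\eta\to0$ proves the claim.

On the event (\ref{eqn:good}) we have $\{w<2\}\supset F$ and $\{w<-1\}\subset G\setminus F$. There the difference $\Phi(\{w<2\})-\Phi(\{w<-1\})$ is at least $\Phi(F)-\Phi(G\setminus F)$. Off that event the difference is still nonnegative. So its expectation is at least $\Phi(F)-\Phi(G\setminus F)-\epsilon/2$. Now take expectations in (\ref{eqn:derivative}) and use (\ref{eqn:small}).
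\end{proof}

\section{An Araki--Lieb Inequality for Mean Entropy}\label{sec:AL}

Throughout this section, $G$ has the Haagerup property and $A,B,Y$ are finite-dimensional $C^*$-algebras, with $Y$ commutative. We fix a $G$-invariant state on $A_G\otimes B_G\otimes Y_G$. All entropies will be conditioned on the whole of $Y_G$, so we write $S_Y(X|Z)$ for $S(X|Z\,Y_G)$, and likewise $I_Y$.

\begin{prop}\label{prop:transport}
Let $F$, $\epsilon$ and $\prec$ be as in Lemma \ref{lem:order}. Then
\begin{align*}
\E\Big[S_Y(B_e|B_{<e}A_{G\setminus F})&-S_Y(B_e|B_{<e}A_F)\Big]\\
&\le\E\Big[S_Y(A_e|A_{\prec e})-S_Y(A_e|A_{\prec e}B_G)\Big]+2\epsilon\log\dim B.
\end{align*}
\end{prop}

\begin{proof}
Take the uniform order $<$ independent of $\prec$. For $k,g\in G$ let
$$\tau(k,g)=\E\, I_Y(B_k;A_g\,|\,B_{<k}A_{\prec g})\ge0.$$
The state and both orders are invariant, so $\tau(e,g)=\tau(g^{-1},e)$. This gives the mass transport identity
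\begin{equation}\label{eqn:mtp}
\sum_{g\in G}\tau(e,g)=\sum_{k\in G}\tau(k,e).
\end{equation}

Fix the order $<$ and define
$$\Phi(\Lambda)=S_Y(B_e|B_{<e})-S_Y(B_e|B_{<e}A_\Lambda).$$
This function is finitary, with values in $[0,2\log\dim B]$, and it does not depend on $\prec$. Moreover,
$$\Phi(\{\preceq g\})-\Phi(\{\prec g\})=I_Y(B_e;A_g\,|\,B_{<e}A_{\prec g}).$$
Apply Lemma \ref{lem:order}(2) and then average over $<$. This shows that the left side of (\ref{eqn:mtp}) is at least
$$\E\Big[S_Y(B_e|B_{<e}A_{G\setminus F})-S_Y(B_e|B_{<e}A_F)\Big]-2\epsilon\log\dim B.$$

For the right side, fix both orders. By the symmetry of mutual information,
$$I_Y(B_k;A_e\,|\,B_{<k}A_{\prec e})=S_Y(A_e|A_{\prec e}B_{<k})-S_Y(A_e|A_{\prec e}B_{\le k}).$$
As $k$ varies, these numbers are the lengths of intervals with disjoint interiors, all of which lie between $S_Y(A_e|A_{\prec e}B_G)$ and $S_Y(A_e|A_{\prec e})$. So the right side of (\ref{eqn:mtp}) is at most $\E[S_Y(A_e|A_{\prec e})-S_Y(A_e|A_{\prec e}B_G)]$.
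\end{proof}

For a single pair of systems, the Araki--Lieb inequality says that $-S(B|A)\le S(A)$. Here is its version for entropy per site.

\begin{thm}\label{thm:AL}
If $G$ has the Haagerup property, then for every invariant state,
$$-\E\, S_Y(B_e|B_{<e}A_G)\le\E\, S_Y(A_e|A_{<e}).$$
\end{thm}

\begin{proof}
Let $s_B=\E\, S_Y(B_e|B_{<e}A_G)$ and $s_A=\E\, S_Y(A_e|A_{<e})$. Given $\epsilon>0$, monotone convergence provides a finite set $F\ni e$ with
$$\E\, S_Y(B_e|B_{<e}A_F)\le s_B+\epsilon,\qquad\E\, S_Y(A_e|A_{F\cap\{<e\}})\le s_A+\epsilon.$$
Let $\prec$ be the order given by Lemma \ref{lem:order}. We estimate the two sides of Proposition \ref{prop:transport}.

The collections $B_{<e}A_{G\setminus F}$ and $B_{>e}A_F$ are disjoint. By Lemma \ref{lem:standard}(3),
$$S_Y(B_e|B_{<e}A_{G\setminus F})\ge-S_Y(B_e|B_{>e}A_F).$$
Reversing $<$ does not change its law. So the left side of the proposition is at least $-2(s_B+\epsilon)$.

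In the same way, $-S_Y(A_e|A_{\prec e}B_G)\le S_Y(A_e|A_{\succ e})$. Conditioning only on sites of $F$ can only increase entropy. So by Lemma \ref{lem:order}(1), each of $\E\, S_Y(A_e|A_{\prec e})$ and $\E\, S_Y(A_e|A_{\succ e})$ is at most $s_A+\epsilon+2\epsilon\log\dim A$. Therefore
$$-2(s_B+\epsilon)\le2(s_A+\epsilon+2\epsilon\log\dim A)+2\epsilon\log\dim B.$$
Let $\epsilon\to0$.
\end{proof}

\section{The Invariant}\label{sec:invariant}

\begin{defn}
Let $(G,M,\varphi)$ be a system and let $B$ be a matrix algebra. A {\bf coupling} is a $G$-invariant state $\omega$ on the algebraic tensor product $B_G\otimes M$ such that $\omega(1\otimes x)=\varphi(x)$ for all $x\in M$. For $g\notin\Lambda\subset G$, define
$$S(B_g|B_\Lambda\, M)=\inf_{\Lambda',\gamma}S(B_g|B_{\Lambda'}\,\M_n).$$
Here $\Lambda'$ ranges over the finite subsets of $\Lambda$, and $\gamma$ ranges over the ucp maps $\M_n\to M$ for all $n$. The entropy is taken in the state $\omega\circ(\id\otimes\gamma)$. Put
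$$s_\omega(B|M)=\E\, S(B_e|B_{<e}\,M),\qquad h(G,M,\varphi)=\sup_{B,\omega}\,-s_\omega(B|M).$$
\end{defn}

Every finite-dimensional $C^*$-algebra is the range of a conditional expectation on some $\M_n$. So the infimum is unchanged if arbitrary finite-dimensional algebras are allowed as domains of $\gamma$. It is clear that $h$ is a conjugacy invariant.

\begin{prop}\label{prop:monotone}
If $(G,M',\varphi')$ embeds in $(G,M,\varphi)$, then $h(G,M',\varphi')\le h(G,M,\varphi)$.
\end{prop}

\begin{proof}
Regard $M'$ as a subalgebra of $M$. The $\varphi$-preserving conditional expectation $P:M\to M'$ is unique, hence equivariant. If $\omega'$ is a coupling with $M'$, then $\omega=\omega'\circ(\id\otimes P)$ is a coupling with $M$ which extends $\omega'$. Every ucp map into $M'$ is also a ucp map into $M$, so $s_\omega(B|M)\le s_{\omega'}(B|M')$.
\end{proof}

The next proposition plays the role of the Kolmogorov--Sinai generator theorem.

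\begin{prop}\label{prop:generator}
Suppose $G$ has the Haagerup property. Let $A\subset M$ be a finite-dimensional unital subalgebra whose translates $\alpha_g(A)$ commute with each other and generate $M$. Then $h(G,M,\varphi)\le S(A)-S(Z(A))$.
\end{prop}

\begin{proof}
There is an equivariant homomorphism $\pi:A_G\to M$ with strongly dense range. Let $\omega$ be a coupling, and pull it back to an invariant state on $B_G\otimes A_G$. We claim that for every $\Lambda\not\ni e$,
\begin{equation}\label{eqn:local}
S(B_e|B_\Lambda\, M)\ge S(B_e|B_\Lambda\, A_G).
\end{equation}

Let $\gamma:\M_n\to M$ be ucp. Its Choi matrix $(\gamma(e_{ij}))_{i,j}$ is a positive element of $\M_n(M)$. By Kaplansky's density theorem, it is the strong limit of a bounded net of positive matrices, each with entries in $\pi(A_F)$ for some finite $F$. These define completely positive maps $\gamma_i$ which converge to $\gamma$ pointwise strongly. Put $c_i=\max(\gamma_i(1),1)^{-1/2}$ and
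$$\gamma_i'(x)=c_i\gamma_i(x)c_i+\tr(x)\big(1-c_i\gamma_i(1)c_i\big),$$
where $\tr$ is the normalized trace. The maps $\gamma_i'$ are ucp and still converge to $\gamma$ pointwise strongly. Each of them lifts to a ucp map into some $A_F$, because $\pi(A_F)$ is isomorphic to a direct summand of $A_F$.

By the Cauchy--Schwarz inequality, $|\omega(b\otimes x)|^2\le\|b\|^2\varphi(x^*x)$. So for finite $\Lambda'\subset\Lambda$, the states $\omega\circ(\id\otimes\gamma_i')$ on $B_e\otimes B_{\Lambda'}\otimes\M_n$ converge to $\omega\circ(\id\otimes\gamma)$. By Lemma \ref{lem:standard}(2), each of them has $S(B_e|B_{\Lambda'}\M_n)\ge S(B_e|B_\Lambda A_G)$. Entropy is continuous in finite dimensions, so (\ref{eqn:local}) follows.

Let $Y=Z(A)$. Pull the state back once more, to $A_G\otimes B_G\otimes Y_G$, by applying the multiplication homomorphism $A\otimes Y\to A$ at each site. Then $Y_g$ is a classical copy of the center of $A_g$. So conditioning on $A_GY_G$ is the same as conditioning on $A_G$, and $S(A_e|Y_e)=S(A)-S(Z(A))$. By (\ref{eqn:local}) and Theorem \ref{thm:AL},
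$$-s_\omega(B|M)\le-\E\, S_Y(B_e|B_{<e}A_G)\le\E\, S_Y(A_e|A_{<e})\le S(A_e|Y_e).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Monotonicity and part (1) are Propositions \ref{prop:monotone} and \ref{prop:generator}.

For part (2), let $M=(A,\varphi)^{\otimes G}$. Write $A=\bigoplus_i\M_{n_i}$, and let the density of $\varphi$ be $\bigoplus_it_i\rho_i$, where each $\rho_i$ has trace one. Let $B=\M_n$ with $n=\max_in_i$. Choose a pure state $\Psi_i$ on $B\otimes\M_{n_i}$ whose restriction to $\M_{n_i}$ has density $\rho_i$. The state $\bigoplus_it_i\Psi_i$ on $B\otimes A$ restricts to $\varphi$, and its entropy is $-\sum_i t_i\log t_i=S(Z(A))$. Its product over $G$ is a coupling $\omega$ with $M$, and
$$s_\omega(B|M)\le S(B_e|A_e)=S(Z(A))-S(A).$$
Together with part (1), this proves part (2).

For part (3), let $M=(\M_k,\varphi_p)^{\otimes G}$ and $A=\M_k$. The centralizer $N_p$ is the range of a state-preserving conditional expectation on $M$. So $h(N_p)\le h(M)=H(p)$.

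For the opposite inequality, restrict the coupling $\omega$ just constructed to $B_G\otimes N_p$. In this case $\omega$ is a product of pure states. Let $F\subset G$ be finite, and let $P_1,\ldots,P_l$ be the spectral projections of the density matrix $\operatorname{diag}(p)^{\otimes F}$. An eigenvalue depends only on how many times each $p_i$ occurs, so $l\le(|F|+1)^k$. The formula $\gamma(x)=\sum_jP_jxP_j$ defines a ucp map from $A_F$ to $N_p$.

Consider the state on $B_F\otimes A_F$ obtained by pulling back along $\gamma$. It is a mixture of at most $l$ pure states, and its restriction to $A_F$ has entropy $|F|H(p)$. So in this state
$$S(B_F|A_F)\le\log l-|F|H(p).$$
On the other hand, the chain rule along the uniform order gives
$$S(B_F|A_F)=\sum_{g\in F}S(B_g|B_{F\cap\{<g\}}A_F)\ge\sum_{g\in F}S(B_g|B_{<g}\,N_p).$$
By invariance, each term on the right has expectation $s_\omega(B|N_p)$. Hence
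$$-s_\omega(B|N_p)\ge H(p)-\frac{k\log(|F|+1)}{|F|}.$$
Since $G$ is infinite, we may let $|F|\to\infty$.
\end{proof}

\section{Bernoulli Shifts}\label{sec:bernoulli}

Two further facts are needed. The first is an analogue of Sinai's factor theorem. Its proof uses the markers and fillers of Keane and Smorodinsky [KS77].

\begin{prop}\label{prop:sinai}
If $G$ has an element of infinite order and $m\le n$, then the $m\times m$ shift over $G$ embeds in the $n\times n$ shift.
\end{prop}

\begin{proof}
We may assume $2\le m<n$. It is enough to treat $G=\Z$. Indeed, every left coset of an infinite cyclic subgroup is identified with $\Z$ up to translation, so an embedding for $\Z$ can be applied on each coset separately.

The diagonal of $\M_n^{\otimes\Z}$ is the algebra of functions of an independent sequence of uniform symbols in $\{0,\ldots,n-1\}$. Call an occurrence of the word $10^{j-1}$ a {\bf marker}, where $j$ is large. Markers cannot overlap, and they have density $\rho=n^{-j}$. Call the intervals between consecutive markers {\bf gaps}. Let $W_\ell$ be the set of words of length $\ell$ that contain no marker. Writing any word of $W_\ell$ into a gap of length $\ell$ leaves the set of markers unchanged. So, given the markers, the words in the gaps are independent and uniformly distributed in the corresponding sets $W_\ell$. The process of markers has entropy at most $H(\rho,1-\rho)$. Hence, if $\ell$ denotes the length of a typical gap,
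\begin{equation}\label{eqn:gaps}
\rho\,\E\log|W_\ell|\ge\log n-H(\rho,1-\rho).
\end{equation}

Fix an integer $t\ge1$ and put $k_\ell=\max(0,\lfloor\log_m|W_\ell|\rfloor-t)$. Choose $W_\ell'\subset W_\ell$ as large as possible with cardinality divisible by $m^{k_\ell}$. Then $|W_\ell'|\ge(1-m^{-t})|W_\ell|$. Identify $W'_\ell$ with $\{1,\ldots,m\}^{k_\ell}\times J_\ell$ for some set $J_\ell$. Call a gap {\bf good} if its word is in $W'_\ell$, and call its $k_\ell$ coordinates {\bf slots}.

Let $y$ be the process which records the markers and which gaps are good. It is a nontrivial factor of a Bernoulli shift, so it is free and ergodic. On the event that a given interval is a good gap, each of its slots carries a copy of $\M_m$, acting on that coordinate alone. These copies commute with all functions of $y$ and with each other. By (\ref{eqn:gaps}), the density of slots is at least
$$(1-m^{-t})\left(\frac{\log n-H(\rho,1-\rho)}{\log m}-(t+1)\rho\right).$$
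Choose $t$, and then $j$, so that this exceeds $1$.

We now assign distinct slots to the integers, as an equivariant function of $y$. Locate each slot at the marker on its left, and number the slots of each gap. Run through all pairs $(u,i)\in\Z\times\{1,2,\ldots\}$ in some order. At stage $(u,i)$, match every unmatched integer $z$ with the $i$-th slot located at $z+u$, if that slot exists and is unmatched. At the end there cannot be both an unmatched integer and an unmatched slot. The slots have density greater than $1$, so by ergodicity every integer is matched almost surely.

Send the copy of $\M_m$ at $z$ to the copy carried by the slot matched with $z$. This defines a shift-equivariant family of commuting unital copies of $\M_m$ in $\M_n^{\otimes\Z}$. A tensor product of matrix algebras has only one tracial state, so this family generates a copy of the $m\times m$ shift.
\end{proof}

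The second fact concerns the center. For sofic groups it is Bowen's theorem [Bo10b]. We include a proof, since no soficity is assumed here and Proposition \ref{prop:transport} gives it quickly.

\begin{prop}\label{prop:center}
Suppose $G$ has the Haagerup property. If the commutative Bernoulli shifts with finite bases $(K,\kappa)$ and $(L,\lambda)$ are conjugate, then $H(\kappa)=H(\lambda)$.
\end{prop}

\begin{proof}
Let $x$ have law $\kappa^G$, and let $z$ be its image under the conjugacy. Let $\epsilon>0$. There is a finite set $F_0$ with $H(x_e|z_{F_0})<\epsilon$. Approximate $z$ by an equivariant function $z'$ of $x$ such that $z'_g$ depends only on $x_{gW}$, where $W$ is finite. If the approximation is close enough, then $H(x_e|z'_{F_0})<\epsilon$ and $H(z'_e)<H(\lambda)+\epsilon$.

Put $F=F_0\cup W^{-1}$. Apply Proposition \ref{prop:transport} with $B$ the algebra of $x_e$, with $A$ the algebra of $z'_e$, and with $Y$ trivial. The variables $z'_g$ with $g\notin F$ do not involve $x_e$. So the left side is at least $H(\kappa)-\epsilon$. Conditional entropies of commutative systems are nonnegative, so the right side is at most $H(\lambda)+\epsilon+2\epsilon\log|K|$. Thus $H(\kappa)\le H(\lambda)$, and the situation is symmetric.
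\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CS}]
Part (1) follows from monotonicity and Theorem \ref{thm:main}(3). Taking uniform weights gives one direction of part (2), and Proposition \ref{prop:sinai} gives the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Part (1) follows from monotonicity and Theorem \ref{thm:main}(2).

For part (2), note that the center of $(A,\varphi)^{\otimes G}$ is the commutative Bernoulli shift with base $Z(A)$. Indeed, the conditional expectation of a central element onto $A_F$ lies in the center of $A_F$, and these expectations converge to the element as $F$ increases to $G$. A conjugacy carries center to center, so $S(Z(A))=S(Z(A'))$ by Proposition \ref{prop:center}. By part (1), $S(A)-S(Z(A))=S(A')-S(Z(A'))$. Adding the two equalities finishes the proof.
\end{proof}

\section{The Hypothesis on the Group}\label{sec:groups}

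The preprint [Op26] constructs a finitely presented group $G$, a finite field $K$, and elements $a,b$ of the group algebra $K[G]$ with $ab=1\ne ba$. For any such group, monotonicity fails completely.

\begin{prop}
Let $K$ be a finite field of characteristic $\ell$. Suppose $a,b\in K[G]$ satisfy $ab=1\ne ba$. Then for every $m$, the $\ell^m\times\ell^m$ shift over $G$ embeds in the $|K|\times|K|$ shift. In particular, the latter has $h=\infty$.
\end{prop}

\begin{proof}
Let $M$ be the algebra of the $|K|\times|K|$ shift. Fix a nontrivial additive character $\chi$ of $K$, and put $\langle f,f'\rangle=\sum_gf(g)f'(g)$ for $f,f'\in K[G]$. The algebra $M$ is generated by the Weyl unitaries $X(f)$ and $Z(f)$. Each of $X$ and $Z$ is a representation of the additive group of $K[G]$, and
$$Z(f')X(f)=\chi(\langle f,f'\rangle)X(f)Z(f').$$
The trace of $X(f)Z(f')$ vanishes unless $f=f'=0$. The group $G$ acts by left multiplication on $f$. Writing $a^*(g)=a(g^{-1})$, we have $\langle fa,f'\rangle=\langle f,f'a^*\rangle$.

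Since $ab=1$, the maps $f\mapsto fa$ and $f'\mapsto f'b^*$ are injective, and $\langle fa,f'b^*\rangle=\langle f,f'\rangle$. So the formulas
$$\theta(X(f))=X(fa),\qquad\theta(Z(f'))=Z(f'b^*)$$
define an equivariant trace-preserving endomorphism of $M$.

The element $c=1-ba$ is a nonzero idempotent with $cb=ac=0$. Hence all of the unitaries $X(fc)$ and $Z(f'c^*)$ commute with $\theta(M)$. Choose $f,f'$ so that $\chi(\langle fc,f'c^*\rangle)=\chi(\langle fc,f'\rangle)\ne1$. Then $X(fc)$ and $Z(f'c^*)$ generate a copy $C$ of $\M_\ell$, all of whose translates commute with $\theta(M)$. Also, $C$ is supported on finitely many sites. So there is a finite symmetric set $D\ni e$ such that $\alpha_g(C)$ and $\alpha_k(C)$ commute whenever $g^{-1}k\notin D$. Put $d=|D|$.

The algebras $\theta^j(\alpha_g(C))$ with different values of $j<md$ commute with each other and with $\theta^{md}(M)$. The diagonal of $\theta^{md}(M)$ is a free commutative Bernoulli shift. By [KST99], it provides an equivariant random coloring $\sigma:G\to\{0,\ldots,d-1\}$ such that $\sigma(g)\ne\sigma(k)$ whenever $g^{-1}k\in D\setminus\{e\}$. For $0\le i<m$ and $g\in G$, embed $C$ in $M$ by
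$$x\mapsto\sum_{j=0}^{d-1}1_{\{\sigma(g)=j\}}\,\theta^{id+j}(\alpha_g(x)).$$
These copies of $\M_\ell$ commute with each other and are permuted equivariantly by $G$. So they generate the $\ell^m\times\ell^m$ shift.

The lower bound in the proof of Theorem \ref{thm:main}(2) holds for every group. By Proposition \ref{prop:monotone}, $h(G,M,\tr)\ge m\log\ell$ for all $m$.
\end{proof}

\end{document}
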